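\documentclass[11pt,leqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Op}{\mathfrak{L}}
\newcommand{\Sy}{\widehat{\mathfrak{L}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hT}{\widehat{\mathcal{T}}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\step}[1]{\smallskip\noindent\textsc{#1}}
\DeclareMathOperator{\dist}{dist}
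\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rat}{rat}

\title{\bf Nonuniqueness for local and nonlocal problems of porous medium type
with two diffusions, and for the martingale problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bounded integrable distributional solutions of $\partial_tu=\Op[\varphi(u)]$ are
known to be unique for every symmetric L\'evy generator $\Op$ and every continuous
nondecreasing $\varphi$. We show that this fails for
\[
\partial_tu-\Op_1[\varphi_1(u)]-\Op_2[\varphi_2(u)]=0\qquad\text{in}\quad\R^N\times(0,T).
\]
There is one pair of increasing bi-Lipschitz functions $\varphi_1,\varphi_2$ for which
zero initial data give infinitely many solutions in $L^\infty\cap C([0,T];L^1)$
whenever neither operator dominates the other. For the uniformly parabolic equation
$\partial_tu=\partial_{x_1}^2\varphi_1(u)+\partial_{x_2}^2\varphi_2(u)$, uniqueness fails
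for every initial datum in $L^1\cap L^\infty$. We also prove that the martingale problem
for uniformly elliptic operators with bounded measurable time-dependent coefficients is
not well-posed in dimension two. This is the case between the uniqueness theorems of
Krylov and Stroock--Varadhan and Nadirashvili's counterexample in dimension three.

\medskip
\noindent\emph{Keywords:} distributional solutions, nonuniqueness, parabolic and elliptic
problems, local and nonlocal operators, martingale problem, convex integration.

\noindent\emph{MSC:} 35A02, 35K55, 35R11, 35Q84, 60J60.
\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for an equation with two nonlinear diffusion terms,
\begin{align}
\partial_tu-\Op_1[\varphi_1(u)]-\Op_2[\varphi_2(u)]&=0
 &&\text{in}\quad Q_T:=\R^N\times(0,T),\label{eq}\\
u(x,0)&=u_0(x)&&\text{on}\quad\R^N.\label{ic}
\end{align}
The functions $\varphi_1,\varphi_2$ are increasing. Each of $\Op_1,\Op_2$ generates a
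symmetric L\'evy process, so it has the form
\begin{equation}\label{levy}
\Op[\psi](x)=\operatorname{tr}\big(\sigma\sigma^TD^2\psi(x)\big)
+\int_{|z|>0}\big(\psi(x+z)-\psi(x)-z\cdot D\psi(x)\one_{|z|\le1}\big)\dd\mu(z)
\end{equation}
with its own matrix $\sigma$ and L\'evy measure $\mu$. The simplest example is
\begin{equation}\label{model}
\partial_tu=\partial_{x_1}^2\varphi_1(u)+\partial_{x_2}^2\varphi_2(u)
\qquad\text{in}\quad\R^2\times(0,T).
\end{equation}

With only one diffusion term, distributional solutions in $L^1\cap L^\infty$ are unique,
and no energy or entropy condition is needed. This was proved for the Laplacian by Brezis
and Crandall \cite{BC}, and for all operators \eqref{levy} by del Teso, Endal and Jakobsen
\cite{DEJa,DEJb}; see \cite{GMP} for merely bounded solutions of fractional equations.
Such theorems give convergence of numerical schemes by compactness alone \cite{DEJc}, and
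weak uniqueness for McKean--Vlasov equations \cite{BR}. For anisotropic equations like
\eqref{model}, well-posedness is known in the class of entropy solutions \cite{CP}. As
there is no convection, one might expect the entropy condition to be superfluous here too.

We prove that it is not. Even with $\varphi_1',\varphi_2'$ bounded above and below by
positive constants, \eqref{model} can have nonzero bounded distributional solutions that
are continuous in time with values in $L^1$ and compactly supported in space and time. The
same nonlinearities destroy uniqueness for a large class of local and nonlocal operators,
and for a related elliptic equation.

Our second result is about the linear counterpart of \eqref{model} and its diffusion process,
\begin{gather}
\partial_t\rho=\partial_{x_1}^2(a_1\rho)+\partial_{x_2}^2(a_2\rho),\label{fp}\\
\mathrm{d}Y^i_t=\sqrt{2a_i(Y_t,t)}\dd W^i_t,\qquad i=1,2,\label{sde}
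\end{gather}
where $W$ is a planar Brownian motion. For bounded, measurable, uniformly elliptic
diffusion coefficients, uniqueness in law holds in dimension one. In dimension two it holds
if the coefficients do not depend on time or have constant trace; see \cite{Kr} and
\cite[Section 7.3]{SV}. Nadirashvili \cite{Na} showed that it fails in dimensions three and
higher, see also \cite{Sa}. As far as we know, the case of time-dependent coefficients in
the plane has remained open. We show that uniqueness fails there, already for diagonal
matrices.

The proofs use convex integration in the form developed in \cite{MS,DS}, and unbounded
laminates as in \cite{AFS}. Oscillations on infinitely many scales are also behind
\cite{Na,Sa}. Our admissible directions are those of diagonal divergence-free matrix
fields, for which laminates on pairwise incompatible states were found in \cite{GN}. The
new ingredients are two geometric constructions, Propositions \ref{prop:chain} and
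\ref{prop:cone}. The first produces laminates near a bounded \emph{totally ordered} set.
The second produces them near a cone of positive matrices of rank one.

\section{Main results}

Throughout, $\mu$ in \eqref{levy} is nonnegative and symmetric with
$\int\min\{|z|^2,1\}\dd\mu<\infty$. We call $\Op$ local if $\mu=0$. The symbol of $-\Op$ is
\[
\Sy(\xi):=|\sigma^T\xi|^2+\int_{|z|>0}\big(1-\cos(z\cdot\xi)\big)\dd\mu(z).
\]
Two conditions appear in the statements:
\begin{align}
&\varphi_1,\varphi_2\text{ are Lipschitz, vanish at $0$, and }
\varphi_1',\varphi_2'\ge\lambda\text{ a.e. for some }\lambda>0.
\tag{$\textup{A}_\varphi$}\label{Aphi}\\
&\sup_{\xi\in\R^N}\frac{\Sy_1(\xi)}{1+\Sy_2(\xi)}
=\sup_{\xi\in\R^N}\frac{\Sy_2(\xi)}{1+\Sy_1(\xi)}=\infty.
\tag{$\textup{A}_{\Op}$}\label{AL}
\end{align}
Condition \eqref{AL} says that neither operator dominates the other. It holds for
\eqref{model}, for Laplacians or fractional Laplacians of any orders acting in
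complementary groups of variables, and for $\Op_1=\partial_{x_1}^2$,
$\Op_2=-(-\Delta)^{\frac12}$ when $N\ge2$.

\begin{definition}\label{def}
A distributional solution of \eqref{eq}--\eqref{ic} is a function
$u\in L^\infty(Q_T)\cap C([0,T];L^1(\R^N))$ with $u(\cdot,0)=u_0$ and
\[
\int_0^T\!\!\int_{\R^N}\big(u\,\partial_t\psi+\varphi_1(u)\Op_1[\psi]
+\varphi_2(u)\Op_2[\psi]\big)\dd x\dd t=0
\qquad\text{for all}\quad\psi\in C_c^\infty(Q_T).
\]
\end{definition}

When $\Op_2=0$, this class is contained in the uniqueness class of
\cite[Theorem 3.1]{DEJb}.

\begin{theorem}[Nonuniqueness 1]\label{thm:1}
There are $\varphi_1,\varphi_2$ satisfying \eqref{Aphi} such that the following holds for
all $N$, all $T>0$, and all $\Op_1,\Op_2$ satisfying \eqref{AL}.

\noindent\textup{(a)} Problem \eqref{eq}--\eqref{ic} with $u_0=0$ has infinitely many
distributional solutions.

\noindent\textup{(b)} If $\Op_1,\Op_2$ are local, these solutions can be chosen with
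compact support in any given nonempty open subset of $Q_T$.

\noindent\textup{(c)} If $\Op_1,\Op_2$ are local and $\Op_1+\Op_2$ is elliptic, there are
infinitely many distributional solutions for every $u_0\in L^1(\R^N)\cap L^\infty(\R^N)$.

\noindent Parts \textup{(a)} and \textup{(b)} also hold for a pair of strictly increasing
$C^\infty$ functions.
\end{theorem}

\begin{theorem}[Nonuniqueness 2]\label{thm:2}
Let $\varphi_1,\varphi_2$ be as in Theorem \ref{thm:1} and $c\in\{0,1\}$. Then
\[
cw-\partial_{x_1}^2\varphi_1(w)-\partial_{x_2}^2\varphi_2(w)-\partial_{x_3}^2w=0
\qquad\text{in}\quad\mathcal D'(\R^3)
\]
has infinitely many bounded solutions with compact support.
\end{theorem}

Thus elliptic uniqueness ($c=1$) and the Liouville property ($c=0$) fail as well.

\begin{theorem}[Martingale problem]\label{thm:3}
Let $N=2$ and $T>0$. There are Borel functions $a_1,a_2:Q_T\to[10^{-4},10^4]$, equal to
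$1$ outside a compact subset of $Q_T$, with the following properties.

\noindent\textup{(a)} Equation \eqref{fp} has two different distributional solutions
$\rho^\pm\in C([0,T];L^1(\R^2))$ which are probability densities at all times and have the
same Gaussian initial datum.

\noindent\textup{(b)} For every $x\in\R^2$, equation \eqref{sde} has two weak solutions
with $Y_0=x$ and different laws.
\end{theorem}

\begin{corollary}[McKean--Vlasov equations]\label{cor}
There are Lipschitz functions $b_1,b_2$ on $[0,\infty)$, bounded above and below by
positive constants, and a probability density $u_0\in C_c^\infty(\R^2)$ such that
\[
\mathrm{d}Y^i_t=b_i\big(u(Y_t,t)\big)\dd W^i_t,\qquad
\operatorname{Law}(Y_t)=u(x,t)\dd x,\qquad u(\cdot,0)=u_0,
\]
has infinitely many weak solutions with pairwise different bounded densities $u$.
\end{corollary}

In the other direction, the argument of \cite{BC,DEJb} survives small perturbations.

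\begin{proposition}[Uniqueness]\label{prop:unique}
Assume \eqref{Aphi} and $\Sy_2\le\eta\Sy_1+C$ for constants $C,\eta\geq0$ with
$\eta\|\varphi_2'\|_{L^\infty}<\lambda$. Then \eqref{eq}--\eqref{ic} has at most one
distributional solution.
\end{proposition}

\begin{remark}
(a) Condition \eqref{AL} is sharp in the following sense. For the bi-Lipschitz pair of
Theorem \ref{thm:1}, uniqueness fails for $(\Op_1,s\Op_2)$ for every $s>0$ if and only if
\eqref{AL} holds. Indeed, if it does not hold, Proposition \ref{prop:unique} applies for
small $s$, or for large $s$ with the indices exchanged.

(b) Degeneracy of the individual operators is not essential. For small $\delta>0$,
\eqref{model} can be rewritten with $\Op_1=\partial_{x_1}^2+\delta\partial_{x_2}^2$,
$\Op_2=\delta\partial_{x_1}^2+\partial_{x_2}^2$, and new nonlinearities satisfying
\eqref{Aphi}.

(c) Our bi-Lipschitz nonlinearities are not $C^1$, and our smooth ones have critical
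points. We do not settle the case of $C^1$ nonlinearities with positive derivatives. The
densities in Theorem \ref{thm:3} are not claimed to be bounded.
\end{remark}

\section{Convex integration}

In this section we assume \eqref{AL}. Put $\T_1:=-\Op_1$, $\T_2:=-\Op_2$, and
$\T_0:=\partial_t$. For Theorem \ref{thm:2} we also allow $\T_0:=c-\partial_t^2$. We look
for $v=(v_0,v_1,v_2)$, with $v_i(x,t)\in\R^m$, that solves the linear equation
\begin{equation}\label{lin}
\T_0v_0+\T_1v_1+\T_2v_2=0
\end{equation}
and takes values in a given closed set $K\subset(\R^m)^3$. On $(\R^m)^3$ we use the
maximum norm $|\cdot|$, with open balls $B(P,r)$.

\subsection{Laminates}

Points $P,Q\in(\R^m)^3$ are \emph{linked} if $P_i=Q_i$ for some $i\in\{0,1,2\}$. A set is
\emph{lamination convex} if it contains the segment between any two of its points that are
linked. A \emph{laminate} is a probability measure obtained from a Dirac mass by finitely
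many splittings
\[
\delta_{sP+(1-s)Q}\longmapsto s\delta_P+(1-s)\delta_Q,
\qquad P,Q\text{ linked},\quad s\in[0,1],
\]
of its atoms. The smallest lamination convex set $E^{lc}$ containing $E$ consists of the
barycentres of laminates supported in $E$. Translates of laminates are laminates, so
$E^{lc}$ is open if $E$ is open. If a laminate is supported in a lamination convex set
$\U$, then all segments used in its construction lie in $\U$, and we call it a laminate in
$\U$. We record one simple fact:
\begin{equation}\label{ball}
\parbox{0.85\textwidth}{each $P\in\overline B(X,r)$ is the barycentre of a laminate in
$\overline B(X,r)$ with mass at least $1-3|P-X|/r$ at $X$.}
\end{equation}
To see this, split each component $P_i\ne X_i$ in turn into $X_i$ and
$X_i+r(P_i-X_i)/|P_i-X_i|$.

\begin{definition}\label{def:flex}
A triple $(\U,K,d)$ is \emph{flexible} if $\U$ is open and lamination convex, $K$ is
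closed, $d:\U\to[0,\infty)$ is upper semicontinuous with $d\ge\dist(\cdot,K)$, and for all
$P\in\U$ and $\eta>0$ there is a laminate $\nu$ in $\U$ with barycentre $P$ and
\begin{equation}\label{flex}
\int d(Q)\dd\nu(Q)\le\eta,\qquad\int|Q-P|\dd\nu(Q)\le d(P)+\eta.
\end{equation}
\end{definition}

\subsection{Waves}

A \emph{cell} is the image of an open axis-parallel cube of $\R^{N+1}$ under the shear
$(x,t)\mapsto(x,t+x_1)$. For $R\subset\R^{N+1}$ write $R_t:=\{x:(x,t)\in R\}$. The slices
of a cell $R$ are boxes. Because of the shear, $\partial R$ has null slices, and for each
$\veps>0$ there is $\chi\in C_c^\infty(R;[0,1])$ with
$|\{x\in R_t:\chi(x,t)\neq1\}|\le\veps$ for \emph{every} $t$. This plays the role of the
shifted grids of \cite{DS}.

A \emph{potential} in an open set $\Omega$ is a family
$\psi_{ij}=-\psi_{ji}\in C_c^\infty(\Omega;\R^m)$, $0\le i,j\le2$. Define
\[
(\Cu\psi)_j:=\sum_{i}\T_i\psi_{ij},\qquad
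\|w\|_*:=\|w\|_{L^\infty(\R^{N+1})}+\sup_t\|w(\cdot,t)\|_{L^1(\R^N)}.
\]
The $\T_i$ commute, so $\Cu\psi$ solves \eqref{lin}. It belongs to
$C_0(\R^{N+1})\cap C_c(\R;L^1(\R^N))$, and it is supported in $\Omega$ if the operators are
local. We call $w\in C_c(\Omega;(\R^m)^3)$ an \emph{$\veps$-wave} in $\Omega$ if some
potential $\psi$ in $\Omega$ satisfies $\|\Cu\psi-w\|_*+\|\psi\|_{L^1}\le\veps$. The sum of
an $\veps$-wave and an $\veps'$-wave is an $(\veps+\veps')$-wave.

\begin{lemma}\label{lem:wave}
Let $A$ be linked to $0$ and $\chi\in C_c^\infty(\Omega)$. There are $(\xi_n,\tau_n)$ with
$|\xi_n|\to\infty$ such that $A\chi\cos(\xi_n\cdot x+\tau_nt)$ is an $\veps_n$-wave in
$\Omega$ with $\veps_n\to0$.
\end{lemma}

\begin{proof}
Let $e:=\exp(\ii(\xi\cdot x+\tau t))$ and define $\hT_j=\hT_j(\xi,\tau)$ by
$\T_je=\hT_je$. For an operator \eqref{levy},
\[
\Op[\chi e]+\Sy(\xi)\chi e=e\Big(\Op[\chi]+2\ii\,\sigma^T\xi\cdot\sigma^TD\chi
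+\int\big(\chi(\cdot+z)-\chi\big)\big(\exp(\ii\xi\cdot z)-1\big)\dd\mu(z)\Big).
\]
Since $\|\chi(\cdot+z)-\chi\|_*\le C\min\{|z|,1\}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{comm}
\|\T_j(\chi e)-\hT_j\chi e\|_*\le C_\chi(1+|\hT_j|)^{1/2}
\end{equation}
for $j=1,2$. For $j=0$ the same bound follows from the Leibniz rule.

Let $A_i=0$. Choose $(\xi_n,\tau_n)$ with $|\xi_n|\to\infty$ and
$|\hT_i|/(1+|\hT_j|)\to\infty$ for both $j\ne i$. If $i\neq0$, this is possible with
$\tau_n=0$ by \eqref{AL}. If $i=0$, take any $|\xi_n|\to\infty$ and then $\tau_n$ large. Put
$\psi_{ij}=-\psi_{ji}:=A_j\operatorname{Re}(\chi e/\hT_i)$ for $j\ne i$, and let the other
entries vanish. By \eqref{comm}, $\|\Cu\psi-A\chi\operatorname{Re}e\|_*\to0$. Clearly also
$\|\psi\|_{L^1}\to0$.
\end{proof}

\subsection{From laminates to solutions}

\begin{proposition}\label{prop:ci}
Let $(\U,K,d)$ be flexible, and assume one of the following:
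\begin{itemize}
\item[\textup{(i)}] $\Op_1,\Op_2$ are local, $\Omega$ is a cell, and
$\bar v\in C(\overline\Omega;\U)$;
\item[\textup{(ii)}] $\Omega=Q_T$, $0\in\U$, $d(P)\le C|P|$ on $\U$, and $\bar v=\Cu\psi$
takes values in $\U$, where $\psi$ is a potential in $\Omega$.
\end{itemize}
Then there is a sequence of distributional solutions $w^n\in C(\R;L^1(\R^N))$ of
\eqref{lin}, vanishing outside $\Omega$, such that $\bar v+w^n\in K$ a.e. in $\Omega$ and
$w^n\to0$ in $\mathcal D'(\R^{N+1})$.
\end{proposition}

\begin{proof}
Let $F:\U\to[0,\infty)$ be continuous and $P\in\U$. Let $F^\flat(P)$ be the infimum of the
numbers $\beta$ with the following property: there is a compact $S\subset\U$ such that, for
every cell $R$ and $\veps>0$, some $\veps$-wave $w$ in $R$ satisfies
\begin{equation}\label{flat}
P+w\in S,\qquad\int_{R_t}F(P+w)\dd x\le\beta|R_t|+\veps\quad\text{for all }t.
\end{equation}
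Taking $w=0$ gives $0\le F^\flat\le F$. The same waves can be used at all points near $P$,
so $F^\flat$ is upper semicontinuous.

\step{Step 1: Nonconstant states.}
Let $S_0\subset\U$ be compact. Let $G:S_0\to\R$ and $F:\U\times\U\to[0,\infty)$ be
continuous, with $F(P,\cdot)^\flat(P)<G(P)$ on $S_0$. We claim that there is a compact $S$,
$S_0\subset S\subset\U$, such that for every cell $R$, $v\in C(\overline R;S_0)$ and
$\veps>0$, some $\veps$-wave $w$ in $R$ satisfies
\begin{equation}\label{loc}
v+w\in S,\qquad\int_{R_t}F(v,v+w)\dd x\le\int_{R_t}G(v)\dd x+\veps\quad\text{for all }t.
\end{equation}
For $P\in S_0$ choose $\beta_P<G(P)$ and $S_P$ as in \eqref{flat} for $F(P,\cdot)$. By
uniform continuity there is $r_P>0$ with $S_P+\overline B(0,r_P)\subset\U$ and
\[
F(P',Q+P'-P)-G(P')\le F(P,Q)-\beta_P\qquad\text{for }P'\in S_0\cap B(P,r_P),\ Q\in S_P.
\]
Finitely many balls $B(P,r_P)$ cover $S_0$. Let $S$ be the union of $S_0$ and the
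corresponding sets $S_P+\overline B(0,r_P)$. Divide $R$ into $J$ cells, each of which $v$
maps into one of these balls. On each take the $(\veps/J)$-wave from \eqref{flat}. Their
sum satisfies \eqref{loc}.

\step{Step 2: Convexity.}
We show that for every laminate $\nu$ in $\U$ with barycentre $P$,
\begin{equation}\label{jensen}
F^\flat(P)\le\int F\dd\nu.
\end{equation}
Let $A$ be linked to $0$ with $S_0:=[P-A,P+A]\subset\U$, and let $G>F^\flat$ be continuous
on $S_0$. Write $\overline G$ for the mean of $G(P+A\cos\theta)$ over
$\theta\in(0,2\pi)$. Given a cell $R$ and $\veps>0$, take a cutoff $\chi$ as above and put
$v:=P+A\chi\cos(\xi_n\cdot x+\tau_nt)$ as in Lemma \ref{lem:wave}. The $R_t$ are boxes of
bounded size and $|\xi_n|\to\infty$. Approximation by trigonometric polynomials therefore
gives
\[
\int_{R_t}G\big(P+A\cos(\xi_n\cdot x+\tau_nt)\big)\dd x\to\overline G\,|R_t|
\qquad\text{uniformly in }t.
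\]
Choosing first $\chi$ and then $n$, we get that $v-P$ is an $\veps$-wave and
$\int_{R_t}G(v)\dd x\le\overline G|R_t|+\veps$ for all $t$. Now add the wave from Step 1,
whose set $S$ does not depend on $R$, $v$ or $\veps$. This proves
$F^\flat(P)\le\overline G$. Letting $G$ decrease to $F^\flat$,
\[
F^\flat(P)\le\frac1{2\pi}\int_0^{2\pi}F^\flat(P+A\cos\theta)\dd\theta.
\]
An upper semicontinuous function on an interval with this sub-mean property is convex:
otherwise, subtract a chord and consider the leftmost maximum point. So $F^\flat$ is convex
between linked points of $\U$, and \eqref{jensen} follows.

\step{Step 3: Halving the defect.}
Call $v$ \emph{admissible} if $v=\bar v+\Cu\psi$ for a potential $\psi$ in $\Omega$ and
$S_0:=\overline{v(\Omega)}$ is a compact subset of $\U$. In particular $\bar v$ is
admissible. Put $E(v):=\sup_t\int_{\Omega_t}d(v)\dd x<\infty$. We claim that for every
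$\veps>0$ there is an admissible $v'=v+\Cu\psi'$ with
\begin{equation}\label{half}
\|\psi'\|_{L^1}\le\veps,\qquad2E(v')\le E(v)+\veps,\qquad
\sup_t\|(v'-v)(\cdot,t)\|_{L^1}\le E(v)+\veps.
\end{equation}
Let $\eta>0$. In case (i) put $\Omega':=\Omega$. In case (ii) we have
$v\in C_c((0,T);L^1)$, so there is a finite union $\Omega'\subset Q_T$ of disjoint cells
with $\int_{\R^N\setminus\Omega'_t}|v|\dd x\le\eta$ for all $t$.

Take continuous functions $d_j>d$ decreasing to $d$. By Dini's theorem, $G:=d_j$ satisfies
$\int_{\Omega_t'}G(v)\dd x\le E(v)+\eta$ for all $t$ when $j$ is large. By \eqref{flex},
each $P\in S_0$ is the barycentre of a laminate in $\U$ with
\[
\int\big(2d_l(Q)+|Q-P|\big)\dd\nu(Q)<G(P)
\]
for some $l$. Translating $\nu$ and using compactness, we may take the same $l$ for all
$P\in S_0$. By \eqref{jensen}, Step 1 applies to $F(P,Q):=2d_l(Q)+|Q-P|$ in each cell of
$\Omega'$. It gives a compact $S\subset\U$ and, for every $\eta'>0$, an $\eta'$-wave $w$ in
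$\Omega'$ with $v+w\in S$ and
\[
\int_{\Omega'_t}\big(2d_l(v+w)+|w|\big)\dd x\le E(v)+\eta+\eta'\qquad\text{for all }t.
\]
Let $\psi'$ be its potential. Neither $S$ nor $d_l$ depends on $\eta'$. Hence for small
$\eta'\le\eta$ the function $v'$ is admissible and
$\int_{\Omega'_t}(2d(v')+|v'-v|)\dd x\le E(v)+2\eta$. In case (ii), the same integral over
$\R^N\setminus\Omega_t'$ is at most $C\eta$, since $d(v')\le C(|v|+|\Cu\psi'-w|)$ there.
This proves \eqref{half}.

\step{Step 4: Conclusion.}
Start from $\bar v$ and apply \eqref{half} with $2^{-k}\veps$ at the $k$-th stage. The
values of $E$ are then summable. So the sum of the increments converges in
$C(\R;L^1(\R^N))$ to a solution $w$ of \eqref{lin} that vanishes outside $\Omega$. Since
$\dist(\cdot,K)\le d$, we have $\bar v+w\in K$ a.e. in $\Omega$. The potentials have total
$L^1$ norm at most $\veps$, so $w\to0$ in $\mathcal D'$ as $\veps\to0$.
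\end{proof}

\section{Nonuniqueness of distributional solutions}

Here $m=1$. For $P,Q\in\R^3$ we write $P<Q$ if $P_i<Q_i$ for all $i$, and we put
$\one:=(1,1,1)$. We need a flexible triple with $K$ on an increasing curve. With two
components instead of three, the product $P_0P_1$ would be affine between linked points,
and this rules out such oscillations. It is the algebraic counterpart of uniqueness for
one diffusion term.

We begin with a degenerate curve. Let $e_0,e_1,e_2$ be the standard basis, with indices
modulo $3$, and let $\Pi$ be the linear map with $\Pi e_k=e_{k+1}$. Define a staircase by
$Z^0:=0$ and $Z^{k+1}-Z^k:=e_k$ for $k\in\mathbb Z$. Let $\triangle_k$ be the relatively
open triangle with vertices $Z^{k-1},Z^k,Z^{k+1}$, and let $M^k$ be its centroid. The map
$P\mapsto Z^k+\Pi^kP$ shifts all these indices by $k$. Any two points of
$\overline{\triangle_k}$ are linked. Explicitly, $Z^{1}=(1,0,0)$, $Z^{-1}=(0,0,-1)$, and
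\begin{align*}
\triangle_1&=\{(a,b,0):0<b<a<1\},&M^1&=\tfrac13(2,1,0),\\
\triangle_0&=\{(a,0,-c):a,c>0,\ a+c<1\},&M^0&=\tfrac13(1,0,-1),\\
\triangle_{-1}&=\{(0,-b,-c):0<b<c<1\},&M^{-1}&=\tfrac13(0,-1,-2).
\end{align*}
If the staircase is perturbed to a strictly increasing one, no two vertices remain linked.
The next lemma shows that the triangles can still be recovered from small neighbourhoods of
their centroids.

\begin{lemma}\label{lem:stair}
Let $\U_n\subset\R^3$ be lamination convex. Call a point \emph{stable} if it has a
neighbourhood contained in $\U_n$ for all large $n$. Assume that, for every $k$, $M^k$ is
stable and $\dist(Z^k,\U_n)\to0$. Then every point of every $\triangle_k$ is stable.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $\triangle_0$. Choose $z^{j,n}\to0$ with
$Z^j+z^{j,n}\in\U_n$. If $|j-l|\le1$, then $Z^j$ is linked to the stable point $M^l$, so
\begin{equation}\label{seg}
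[Z^j,M^l]+z^{j,n}\subset\U_n\qquad\text{for large }n.
\end{equation}
Let $j\in\{-1,0,1\}$, and let $P=(a,0,-c)$ lie on the open segment $(Z^j,M^0)$, close to
$Z^j$. Then $a,c\in(0,1)\setminus\{\frac23\}$ and $P^n:=P+z^{j,n}\in\U_n$.

There is $Q^+\in(Z^0,M^1)\cup(Z^1,M^1)$ with $Q^+_0=a$, and it has $Q^+_1>0$. The
coordinate with index $0$ is not constant on these two segments. So \eqref{seg} gives
points $Q^{+,n}\in\U_n$ with $Q^{+,n}\to Q^+$ and $Q^{+,n}_0=P^n_0$. In the same way, there
is $Q^-\in(Z^0,M^{-1})\cup(Z^{-1},M^{-1})$ with $Q^-_2=-c$ and $Q_1^-<0$, and there are
$Q^{-,n}\in\U_n$ with $Q^{-,n}\to Q^-$ and $Q^{-,n}_2=P^n_2$.

Both segments $[P^n,Q^{\pm,n}]$ lie in $\U_n$. Hence, for small $\delta>0$, large $n$, and
all $|s|\le\delta$, the set $\U_n\cap\{Q:Q_1=s\}$ contains a point within distance
$C_P\delta$ of $P$.

Given $V\in\triangle_0$, choose three such points $P$, one for each $j$, so that $V$ is in
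the relative interior of their convex hull. The sections $\U_n\cap\{Q_1=s\}$ are convex. If
$\delta$ is small and $n$ is large, they therefore contain a disc of fixed radius around
$V+se_1$ for all $|s|\le\delta$. So $V$ is stable.
\end{proof}

\begin{proposition}\label{prop:chain}
There is a flexible triple $(\U,K,d)$ in $\R^3$ such that $\U$ and $K$ are bounded,
$0\in\U$, $d(P)\le C|P|$, and
\[
K\subset\{(r,\varphi_1(r),\varphi_2(r)):r\in\R\}
\]
for a pair satisfying \eqref{Aphi}. The same is true for a pair of strictly increasing
$C^\infty$ functions vanishing at $0$.
\end{proposition}

\begin{proof}
\step{Step 1: A bounded increasing chain.}
For a large integer $n$ and $k\in\mathbb Z$, let
\begin{equation}\label{Dk}
D_k:=2^{-|k|/n}I\qquad\text{or}\qquad
D_k:=\operatorname{diag}\big((1+|k|/n)^{-2},\,2^{-|k|/n},\,2^{-|k|/n}\big).
\end{equation}
The first choice will give \eqref{Aphi} and the second smoothness. Define
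\[
X^0:=0,\qquad X^{k+1}-X^k:=D_k\big(e_k+\tfrac1n\one\big),\qquad
\Phi_k(P):=X^k+D_k\Pi^kP.
\]
The sequence $X^k$ is bounded and $X^k<X^{k+1}$. The maps $\Phi_k$ and their inverses
preserve links. Since $D_k^{-1}D_{k+1}\to I$ uniformly in $k$ as $n\to\infty$, for each
fixed $j$ and $P$ we have
\begin{equation}\label{charts}
\Phi_k^{-1}\Phi_{k+j}(P)\to Z^j+\Pi^jP\qquad\text{as }n\to\infty,\text{ uniformly in }k.
\end{equation}
Put
\[
B:=B(M^0,\tfrac1{20}),\qquad O:=\{\theta V:V\in B,\ 0<\theta<\tfrac9{10}\},\qquad
\U:=\Big(\bigcup_{k}\Phi_k(O)\Big)^{lc}.
\]
The set $O$ is open, $0\in\overline O$, and $M^0\in O$ because $\frac98M^0\in B$. The set
$\U$ is open, bounded and lamination convex.

For any integers $k_n$, \eqref{charts} shows that $\U_n:=\Phi_{k_n}^{-1}(\U)$ satisfies the
assumptions of Lemma \ref{lem:stair}. Since the $k_n$ are arbitrary, we conclude:
\begin{equation}\label{robust}
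\parbox{0.85\textwidth}{if $\Sigma\subset\triangle_{-1}\cup\triangle_0\cup\triangle_1$ is
compact and $n$ is large, then $\Phi_k(\Sigma)\subset\U$ for all $k$.}
\end{equation}

\step{Step 2: Splitting off mass near a vertex.}
Each $V=(a,b,-c)\in\overline B$ can be written as $V=(1-s)V'+sV''$, where
\begin{align*}
s&=\tfrac{2b}{a},&V'&=\big(a,0,-\tfrac{c}{1-s}\big),&V''&=\big(a,\tfrac a2,0\big)
&&\text{if }b\ge0,\\
s&=-\tfrac{2b}{c},&V'&=\big(\tfrac a{1-s},0,-c\big),&V''&=\big(0,-\tfrac c2,-c\big)
&&\text{if }b\le0.
\end{align*}
The points $V',V''$ are linked to each other and to $0$. We have
$\frac{17}{60}\le a,c\le\frac{23}{60}$, $s\le\frac6{17}$, and
$\frac{23}{60}(1+\frac{17}{11})<1$. So the points $V',V''$ form a compact set
$\Sigma\subset\triangle_{-1}\cup\triangle_0\cup\triangle_1$. Fix $n>4$ so large that
\eqref{robust} holds for this $\Sigma$, and that $M^1$ and $M^0+\frac1n\one$ belong to
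$\U$. The latter is possible because $\Phi_0$ is the identity and $M^0,M^1$ are stable.

Let $P=\Phi_k(\theta V)$ with $V\in B$ and $0<\theta<\frac9{10}$. We claim:
\begin{equation}\label{absorb}
\parbox{0.85\textwidth}{$P$ is the barycentre of laminates in $\U$ with mass at least
$1-\theta$ at a point of $\Phi_k(O)$ arbitrarily close to $X^k$.}
\end{equation}
Take $X\in O$ so close to $0$ that $\tilde V:=V-X/\theta\in B$ and
$\Phi_k(X+\Sigma)\subset\U$. Split $\theta V=X+\theta\tilde V$ into $X+\theta\tilde V'$ and
$X+\theta\tilde V''$. Split the first of these as $(1-\theta)X+\theta(X+\tilde V')$, and
the second likewise. Applying $\Phi_k$ proves \eqref{absorb}.

\step{Step 3: A point $X^*\in\U$ with $X^0<X^*<X^1$.}
Write $\delta:=1/n$, so that $X^1=(1+\delta,\delta,\delta)$. Take $p,q\in\U$ close to $X^0$
and $X^1$ respectively. Then $p+M^1$ and $q+M^0-Z^1$ belong to $\U$, and they are linked to
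$p$ and $q$ respectively. Hence
\[
p':=p+3(q_1-p_1)M^1\in\U,\qquad q':=q+3(q_2-p_2)(M^0-Z^1)\in\U.
\]
Since $p'_1=q_1$ and $q'_2=p_2$, the segments $[p',q]$ and $[p,q']$ lie in $\U$. As
$(p,q)\to(X^0,X^1)$, we have $p'\to(2\delta,\delta,0)$ and $q'\to(1-\delta,\delta,0)$. So
the two segments meet the plane $\{Q_0=\frac12\}$ at points that tend to
$(\frac12,\delta,b)$ and $(\frac12,b',0)$, with $b,b'\in(0,\delta)$. The two intersection
points are linked, so their midpoint $X^*$ lies in $\U$. It satisfies $X^0<X^*<X^1$ if
$(p,q)$ is close enough to $(X^0,X^1)$.

\step{Step 4: Flexibility.}
Let $K$ be the closure of $\{X^*\}\cup\{X^k:k\in\mathbb Z\}$. Let $L$ be the diameter of
$\U$, and choose $r$ with $\overline B(X^*,r)\subset\U$. Define $d(P)$ as the infimum of the
numbers
\begin{equation}\label{cand}
L,\qquad(1+3L/r)|P-X^*|,\qquad
\big(1+4L\|D_k^{-1}\|\big)|P-X^k|\quad\text{for those $k$ with }P\in\Phi_k(O).
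\end{equation}
Then $d$ is upper semicontinuous and $d\ge\dist(\cdot,K)$.

Let $g(P)$ be the infimum of $\int d\dd\nu$ over laminates in $\U$ with barycentre $P$, and
let $\bar g:=\sup_\U g\le L$. We have $g(P)\le\int g\dd\nu$ for each such laminate. By
\eqref{absorb}, $g\le\frac9{10}\bar g$ on every $\Phi_k(O)$, and hence on $\U$. Thus $g=0$.

This gives \eqref{flex} with $L$ in place of $d(P)$ on the right-hand side. For the other
numbers in \eqref{cand}, start from the laminate in \eqref{ball} or \eqref{absorb}. It has
mass $1-\theta$ at a point $X$ where $d$ is zero or arbitrarily small. Split the remaining
atoms using $g=0$. The result has $\int d\dd\nu$ arbitrarily small and
\[
\int|Q-P|\dd\nu(Q)\le|X-P|+\theta L.
\]
Here $\theta\le3|P-X^*|/r$ in the first case and $\theta\le4\|D_k^{-1}\||P-X^k|$ in the
second. If $|P-X^*|>r$, the second number in \eqref{cand} exceeds $L$ and can be ignored.
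This proves \eqref{flex}.

\step{Step 5: The nonlinearities.}
Translate everything so that $X^*=0$. The set $K$ is totally ordered by $<$, and its only
accumulation points are its two endpoints.

For the first choice in \eqref{Dk}, join consecutive points by segments, and continue in
the direction $\one$ beyond the endpoints. The resulting curve has finitely many
directions, all with positive components. It is therefore the graph of a pair satisfying
\eqref{Aphi}.

For the second choice, interpolate between consecutive points by rescaled copies of one
strictly increasing function in $C^\infty([0,1])$ whose derivatives all vanish at $0$ and
$1$. On the $k$-th interval the $j$-th derivatives are $O((1+|k|)^{2j}2^{-|k|/n})$ for
$j\geq1$. Hence they tend to $0$ at the endpoints of $K$, and $\varphi_1,\varphi_2$ extend
to strictly increasing $C^\infty$ functions on $\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
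Take $(\U,K,d)$ from Proposition \ref{prop:chain} and put
$\Gamma(r):=(r,\varphi_1(r),\varphi_2(r))$. Then $u$ solves \eqref{eq} exactly when
$\Gamma(u)$ solves \eqref{lin}.

(a), (b) Let $\Omega=Q_T$ for (a). For (b), let $\Omega$ be a cell whose closure lies in the
given set. Fix a potential $\psi$ in $\Omega$ with $(\Cu\psi)_0\not\equiv0$. For small $s$,
Proposition \ref{prop:ci} applies to $\bar v:=s\,\Cu\psi$. The functions $(\bar v+w^n)_0$
are bounded, belong to $C([0,T];L^1)$, vanish outside $\Omega$, and solve \eqref{eq}. They
converge to $s(\Cu\psi)_0$ in $\mathcal D'$. The set of solutions thus has an infinite
closure in $\mathcal D'$, so it is infinite.

(c) The equation now reads $\partial_tu=\operatorname{div}(a(u)Du)$ with a bounded,
uniformly elliptic matrix $a$. It has a distributional solution $\bar u$ that is continuous
in $Q_T$. This is classical: smooth $\varphi_i$ and $u_0$, and pass to the limit using the
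maximum principle, the $L^1$ contraction, and the De Giorgi--Nash estimate
\cite[Chapters III and V]{LSU}. Since $\bar u$ is integrable and $0\in\U$, there is a cell
$\Omega\Subset Q_T$ with $\Gamma(\bar u)\in\U$ on $\overline\Omega$. Argue as in (b) with
$\bar v:=\Gamma(\bar u)+s\,\Cu\psi$. The solutions obtained equal $\bar u$ outside $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Repeat the proof of Theorem \ref{thm:1}(b) with $N=2$, $t=x_3$,
$\Op_i=\partial_{x_i}^2$, and $\T_0=c-\partial_t^2$.
\end{proof}

\section{Nonuniqueness for the martingale problem}

Now $m=2$. We write $P_i=(v_i,y_i)$ with $v_i>0$, and define
\[
h_i:=\frac{y_i}{v_i},\qquad\osc P:=\max_ih_i-\min_ih_i,\qquad
\rat P:=\frac{\max_iv_i}{\min_iv_i},\qquad\ell(P):=v_0+v_1+v_2.
\]
Suppose that $v$ and $y$ both solve \eqref{lin} with $\Op_i=\partial_{x_i}^2$. If
$\osc=0$ everywhere, then $v_0$ and $y_0$ solve \eqref{fp} with the \emph{same}
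coefficients $a_i=v_i/v_0$, and $\rat$ controls the ellipticity. We will reduce $\osc$ at
the cost of increasing $\rat$, and then restore $\rat$ with little effect on $\osc$. Put
\begin{align*}
K^\circ&:=\{P:\ \osc P=0,\ |h_0|<1,\ \rat P<10^4\},\\
\A&:=\{P:\ \max_i|h_i|+9\osc P<1,\ \rat P<2\}.
\end{align*}

\begin{proposition}\label{prop:cone}
Let $\U:=(\A\cup K^\circ)^{lc}$ and $K:=\overline{K^\circ}$. Then $(\U,K,d)$ is flexible for
a suitable $d$.
\end{proposition}

\begin{proof}
\step{Step 1: Reducing the oscillation.}
Let $h^\pm\in\R^3$ satisfy $h_i^\pm=h_i$ for one index $i$, and
$h_j=\omega_jh_j^++(1-\omega_j)h_j^-$ with $\omega_j\in[\frac19,\frac89]$ for $j\ne i$. Put
$\omega_i:=\frac12$, and define $P^\pm$ by the quotients $h^\pm$ and
\[
v_j^+:=2\omega_jv_j,\qquad v_j^-:=2(1-\omega_j)v_j,\qquad j=0,1,2.
\]
Then $P^+$ and $P^-$ are linked, $P=\frac12(P^++P^-)$, and $\rat P^\pm\le8\rat P$.

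Let $P\in\A$ with $s:=\osc P>0$. Order the indices so that $h_j\le h_i\le h_k$, and put
$h_*:=h_i$ and $\alpha:=\frac23s$. Split $P$ as above with
\[
(h^+_j,h^+_i,h^+_k)=h_*\one+(\alpha,0,2\alpha),\qquad
(h^-_j,h^-_i,h^-_k)=h_*\one-(2\alpha,0,\alpha).
\]
The weights satisfy $\omega_j\in[\frac16,\frac23]$ and $\omega_k\in[\frac13,\frac56]$. In
increasing order, each new triple has the form $(\bar h-\alpha,\bar h,\bar h+\alpha)$ with
$|\bar h-h_*|=\alpha$. Split it once more, into
\[
(\bar h,\ \bar h,\ \bar h+\tfrac34s)\qquad\text{and}\qquad(\bar h-\tfrac34s,\ \bar h,\ \bar h).
\]
The weights are $\frac19$ for the smallest entry and $\frac89$ for the largest. We obtain
four atoms. Each has $\osc=\frac34s$ and $\rat<128$, and its quotients lie within
$\frac{17}{12}s$ of $h_*$.

\step{Step 2: Restoring the ratio.}
Consider any state $Q$, with parameters $(v,h)$, an index $i$, and $\kappa\ge2$. Define
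$\theta\in(0,\frac12]$ by $\theta\kappa+(1-\theta)/30=1$, so that
$\frac{29}{30}\le\theta\kappa\le1$. Let $Q'$ and $X$ agree with $Q$ in the component $i$.
For $j\ne i$, let their parameters be
\[
Q':\quad\Big(\kappa v_j,\ h_i+\frac{h_j-h_i}{\theta\kappa}\Big),\qquad\qquad
X:\quad\Big(\frac{v_j}{30},\ h_i\Big).
\]
Then $Q'$ and $X$ are linked, $Q=\theta Q'+(1-\theta)X$, and $\osc X=0$. In passing from
$Q$ to $Q'$, the interval $[\min h,\max h]$ is dilated about one of its points by a factor
between $1$ and $\frac{30}{29}$.

Take one of the four atoms from Step 1, and fix $\kappa_i:=2v_i/\min_jv_j$ using its
parameters. Perform the splitting for $i=0,1,2$ in turn, each time continuing with $Q'$. Up
to a common factor, the $i$-th splitting replaces $v_i$ by $\frac12\min_jv_j$. So
$\rat<256$ throughout, the three atoms $X$ have $\rat<30\cdot256<10^4$, and the last atom
$Q'$ has $\rat=1$.

The last atom also has $\osc\le(\frac{30}{29})^3\frac34s\le\frac56s$. The interval of
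quotients has thus grown by at most $\frac1{12}s$, and all quotients lie within $\frac32s$
of $h_*$. Since $\frac32s+9\cdot\frac56s=9s$, the last atom belongs to $\A$, and the atoms
$X$ belong to $K^\circ$. The weight of the last atom times its parameter $v_j$ equals
\[
v_j\theta_j\prod_{i\ne j}\theta_i\kappa_i\le\tfrac12v_j.
\]
Because $\ell$ is linear, we have shown that $P$ is the barycentre of a laminate $\nu$ with
\begin{equation}\label{mass}
\operatorname{supp}\nu\subset\A\cup K^\circ,\qquad
\int_{\A\setminus K^\circ}\ell\dd\nu\le\tfrac12\ell(P).
\end{equation}
If $P\in\A$ and $\osc P=0$, then $P\in K^\circ$ and \eqref{mass} holds with $\nu=\delta_P$.

\step{Step 3: $\U$ is open.}
As $\A$ is open, it is enough to show that every $X\in K^\circ$ is an interior point of
$\U$. For $P$ near $X$, write $P=\theta P'+(1-\theta)P''$ with $P_0'=P_0''=P_0$ and, for
$j=1,2$,
\[
P'_j:=\Big(v_0,\ h_0v_0+\frac{y_j-h_0v_j}{\theta}\Big),\qquad
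P''_j:=\frac{v_j-\theta v_0}{1-\theta}\,(1,h_0).
\]
Fix a small $\theta>0$, depending on $X$. For all $P$ close enough to $X$ we then have
$P''\in K^\circ$ and $P'\in\A$. Hence $P\in\U$.

\step{Step 4: Flexibility.}
The set $\U$ lies in the convex cone $\{|y_i|<v_i\text{ for all }i\}$, where
$|P|\le\ell(P)$. So every laminate in $\U$ with barycentre $P$ satisfies
$\int|Q-P|\dd\nu\le2\ell(P)$. For $X\in K^\circ$ choose $r_X>0$ with
$\overline B(X,r_X)\subset\U$, and let $L_X$ be the maximum of $2\ell$ on this ball. Define
$d(P)$ as the infimum of
\[
2\ell(P)\qquad\text{and}\qquad(1+3L_X/r_X)|P-X|\quad
\text{for those }X\in K^\circ\text{ with }P\in B(X,r_X).
\]
This function is upper semicontinuous and vanishes on $K^\circ$. Also
$d\ge\dist(\cdot,K)$, because $0\in K$.

Every $P\in\U$ is the barycentre of a laminate supported in $\A\cup K^\circ$. Iterating
\eqref{mass} $k$ times gives a laminate with $\int d\dd\nu\le2^{1-k}\ell(P)$. This proves
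\eqref{flex} with $2\ell(P)$ in place of $d(P)$. If $P\in B(X,r_X)$, first use \eqref{ball},
and then split the atoms other than $X$ in this way. The result satisfies
$\int|Q-P|\dd\nu\le|P-X|+3L_X|P-X|/r_X$. Hence \eqref{flex} holds.
\end{proof}

We use the superposition principle \cite[Theorem 2.6]{Fi} in the following form. Let
$a_1,a_2\ge0$ be bounded Borel functions, and let $\rho\in C([t_1,T];L^1(\R^2))$ be a curve
of probability densities solving \eqref{fp} in distributions. Then there is a measurable
family of laws $\mathbb P_z$ on $C([t_1,T];\R^2)$ with two properties. For
$\rho(z,t_1)\dd z$-a.e. $z$, $\mathbb P_z$ solves the martingale problem of \eqref{sde}
started from $z$ at time $t_1$. The mixture $\int\mathbb P_z\,\rho(z,t_1)\dd z$ has
marginals $\rho(x,t)\dd x$. Recall also that solutions of the martingale problem are
exactly the laws of weak solutions \cite{SV}.

\begin{proof}[Proof of Theorem \ref{thm:3}]
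(a) Let $\Op_i=\partial_{x_i}^2$, let $\rho(\cdot,t)$ be the heat kernel at time $1+t$, and
let $\Omega\Subset Q_T$ be a cell. The pair $(v,y)=(\rho\one,0)$ solves \eqref{lin} and
takes values in $K^\circ\subset\U$. Take a scalar potential $\psi$ in $\Omega$ with
$(\Cu\psi)_0\not\equiv0$, so small that $(\rho\one,\Cu\psi)\in\U$ on $\overline\Omega$.

Propositions \ref{prop:ci} and \ref{prop:cone} give a solution $(v,y)\in C([0,T];L^1)$ of
\eqref{lin} that takes values in $K$ a.e. and equals $(\rho\one,0)$ outside $\Omega$. Since
$y_0$ can be taken close to $(\Cu\psi)_0$ in $\mathcal D'$, we may assume
$y_0\not\equiv0$. Choose Borel representatives with values in $K$. Put $a_i:=v_i/v_0$ where
$v_0>0$ and $a_i:=1$ elsewhere. By the definition of $K$,
\[
10^{-4}\le a_i\le10^4,\qquad v_i=a_iv_0,\qquad y_i=a_iy_0,\qquad|y_0|\le v_0.
\]
Hence $\rho^\pm:=v_0\pm y_0$ are different nonnegative solutions of \eqref{fp}. Both equal
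$\rho$ outside $\Omega$. Testing \eqref{lin} for the compactly supported differences with
functions of $t$ shows that they have mass one.

(b) Choose $t_1>0$ with $\overline\Omega\subset\{t>t_1\}$. Let $\mathbb P_z^\pm$ be given by
the superposition principle for $\rho^\pm$ on $[t_1,T]$. The densities $\rho^\pm$ agree and
are positive at time $t_1$, and they differ later. So $\mathbb P_z^+\ne\mathbb P_z^-$ on a
set of positive Lebesgue measure.

Given $x$, run $x+\sqrt2\,W$ up to time $t_1$. Its position $z$ at that time has a law
equivalent to Lebesgue measure. Continue with $\mathbb P^+_z$ or with $\mathbb P^-_z$. This
gives two solutions of the martingale problem started from $x$. Their conditional laws
given $Y_{t_1}$ differ, so they are different.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Translate the bi-Lipschitz configuration of Proposition \ref{prop:chain} by $r_0\one$, with
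$r_0$ so large that $K\subset(0,\infty)^3$. Below the lower endpoint of $K$, replace the
curve by the straight line through that endpoint and the origin. The new $\varphi_i$
satisfy \eqref{Aphi} and are linear near $0$. So $b_i(r):=(2\varphi_i(r)/r)^{1/2}$ has the
stated properties.

Let $u_0\in C_c^\infty(\R^2)$ be a probability density with $\max u_0>r_0$. The continuous
solution $\bar u\ge0$ of \eqref{model} has mass one and takes the value $r_0$ somewhere in
$Q_T$. The proof of Theorem \ref{thm:1}(c), in a small cell around that point, gives
infinitely many bounded nonnegative solutions of mass one. Apply the superposition
principle to each of them, with $a_i=b_i(u)^2/2$.
\end{proof}

\section{Uniqueness when one operator dominates}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
Let $u,\tilde u$ be two solutions, and put $U:=u-\tilde u$ and
$Z_i:=\varphi_i(u)-\varphi_i(\tilde u)$. These functions belong to $C([0,T];L^1\cap L^2)$.
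Their unitary Fourier transforms satisfy
$\partial_t\widehat U=-\Sy_1\widehat Z_1-\Sy_2\widehat Z_2$. As in \cite{BC,DEJb}, consider
$H(t):=\int|\widehat U|^2(1+\Sy_1)^{-1}\dd\xi$. Then
\begin{align*}
\tfrac12H'&=-\int Z_1U\dd x
+\operatorname{Re}\int\frac{\widehat Z_1-\Sy_2\widehat Z_2}{1+\Sy_1}\,
\overline{\widehat U}\dd\xi\\
&\le-\big(\lambda-\eta\|\varphi_2'\|_{L^\infty}\big)\|U\|_{L^2}^2+C\|U\|_{L^2}H^{1/2}
\le C'H.
\end{align*}
Since $H(0)=0$, Gr\"onwall's inequality gives $U=0$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AFS} K. Astala, D. Faraco, L. Sz\'ekelyhidi Jr., Convex integration and the $L^p$
theory of elliptic equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 7 (2008)
1--50.

\bibitem{BR} V. Barbu, M. R\"ockner, Uniqueness for nonlinear Fokker--Planck equations and
weak uniqueness for McKean--Vlasov SDEs, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 9
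(2021) 702--713.

\bibitem{BC} H. Brezis, M. G. Crandall, Uniqueness of solutions of the initial-value problem
for $u_t-\Delta\varphi(u)=0$, \emph{J. Math. Pures Appl.} (9) 58 (1979) 153--163.

\bibitem{CP} G.-Q. Chen, B. Perthame, Well-posedness for non-isotropic degenerate
parabolic-hyperbolic equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20
(2003) 645--668.

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., On admissibility criteria for weak
solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010) 225--260.

\bibitem{DEJa} F. del Teso, J. Endal, E. R. Jakobsen, Uniqueness and properties of
distributional solutions of nonlocal equations of porous medium type, \emph{Adv. Math.} 305
(2017) 78--143.

\bibitem{DEJb} F. del Teso, J. Endal, E. R. Jakobsen, On distributional solutions of local
and nonlocal problems of porous medium type, \emph{C. R. Math. Acad. Sci. Paris} 355 (2017)
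1154--1160.

\bibitem{DEJc} F. del Teso, J. Endal, E. R. Jakobsen, Robust numerical methods for nonlocal
(and local) equations of porous medium type. Part I: Theory, \emph{SIAM J. Numer. Anal.} 57
(2019) 2266--2299.

\bibitem{Fi} A. Figalli, Existence and uniqueness of martingale solutions for SDEs with
rough or degenerate coefficients, \emph{J. Funct. Anal.} 254 (2008) 109--153.

\bibitem{GN} A. Garroni, V. Nesi, Rigidity and lack of rigidity for solenoidal matrix
fields, \emph{Proc. R. Soc. Lond. A} 460 (2004) 1789--1806.

\bibitem{GMP} G. Grillo, M. Muratori, F. Punzo, Uniqueness of very weak solutions for a
fractional filtration equation, \emph{Adv. Math.} 365 (2020) 107041.

\bibitem{Kr} N. V. Krylov, On It\^o's stochastic integral equations, \emph{Theory Probab.
Appl.} 14 (1969) 330--336.

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov, N. N. Ural'ceva, \emph{Linear and
Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

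\bibitem{MS} S. M\"uller, V. \v Sver\'ak, Convex integration for Lipschitz mappings and
counterexamples to regularity, \emph{Ann. of Math.} (2) 157 (2003) 715--742.

\bibitem{Na} N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet
problem for uniformly elliptic operators, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4)
24 (1997) 537--549.

\bibitem{Sa} M. V. Safonov, Nonuniqueness for second-order elliptic equations with
measurable coefficients, \emph{SIAM J. Math. Anal.} 30 (1999) 879--895.

\bibitem{SV} D. W. Stroock, S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes},
Springer, 1979.

\end{thebibliography}
\end{document}
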